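\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Imn}{\operatorname{Im}}
\newcommand{\Ren}{\operatorname{Re}}
\newcommand{\lap}{\lessapprox}
\newcommand{\us}{u^\sharp}
\newcommand{\EE}{\mathcal E}
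\newcommand{\MM}{\mathcal M}
\newcommand{\YY}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sch}{(\ii\partial_t+\Delta)}
\title[The three-dimensional cubic NLS at critical regularity]{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation at critical Besov regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the defocusing cubic Schr\"odinger equation on $\R^3$ is globally well posed for arbitrary data in the scale-invariant space $\dot B^{1/2}_{2,q}$ when $q>0$ is at most an absolute constant, and that the solutions of finite mass scatter. No symmetry or spatial decay is assumed. This extends the theorem of Su and Zhao from $s>\frac12$ to the critical regularity. We also obtain uniform scattering bounds in $H^{1/2}$ up to a power of a logarithm. The case $q=2$ remains open. The main ingredient is a Strichartz estimate at frequency $k$ on time intervals of length $\exp(k^\alpha)$, proved together with a pointwise bound for the high frequencies.
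\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
This paper concerns large solutions of
\begin{equation}\label{eq:NLS}
 \Sch u=F(u):=|u|^2u,\qquad u(0)=u_0,\qquad x\in\R^3 .
\end{equation}
The rescaling
\begin{equation}\label{eq:scaling}
 u^\lambda(t,x)=\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x)
\end{equation}
maps solutions to solutions. It preserves the $L^5_{t,x}$ norm of the solution and the $\dot H^{1/2}$ norm of the datum, and it also leaves each Besov space $\dot B^{1/2}_{2,q}$ invariant. The equation is locally well posed in $\dot H^{1/2}=\dot B^{1/2}_{2,2}$ \cite{CW}, but no known conservation law controls this norm.

\begin{conjecture}
Every $u_0\in\dot H^{1/2}(\R^3)$ gives a global solution of \eqref{eq:NLS} that scatters in $\dot H^{1/2}$.
\end{conjecture}

Scattering in $H^1$ is due to Ginibre and Velo \cite{GV}. Bourgain \cite{Bourgain} was the first to go below the energy space. The $I$-method and the interaction Morawetz estimate of Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT02,CKSTT04} gave scattering in $H^s$ for $s>\frac45$. Dodson \cite{Dodson13} lowered the threshold to $\frac57$, and Su \cite{Su} to $\frac{49}{74}$. The whole range $s>\frac12$ was reached by Dodson \cite{Dodson19} for radial data and by Su and Zhao \cite{SZ} for general data. Wang \cite{Wang} has since proved a two-dimensional counterpart, also above the critical regularity.

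At the critical regularity, Kenig and Merle \cite{KM} proved the conjecture for solutions that are assumed to stay bounded in $\dot H^{1/2}$. The unconditional results of Dodson \cite{DodsonCritical,DodsonBesov} and Shen--Wu \cite{ShenWu} require the datum to lie in a space modelled on $L^r$ with $r<2$, such as $\dot W^{11/7,7/6}$, so that the free evolution gains regularity for $t\ne0$. We know of no earlier large-data result in a scale-invariant space modelled on $L^2$.

\subsection{The logarithmic obstruction}
The size of a datum near frequency $\lambda$ is measured by
\begin{equation}\label{eq:kappa}
 \kappa(\lambda)=\lambda^{-1/2}\bigl\|\min\{|\xi|,\lambda\}\,\widehat{u_0}\bigr\|_2,
 \qquad
 \int_0^\infty\kappa(\lambda)^2\,\frac{\mathrm d\lambda}{\lambda}=2\|u_0\|_{\dot H^{1/2}}^2 .
\end{equation}
After the rescaling \eqref{eq:scaling}, the low frequencies have energy of order $\kappa(\lambda)^2$, while the mass and the length of the time interval grow like powers of $\lambda$. One must show that the high frequencies do not feed the low ones during this long time.

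In \cite{SZ} this is done by an induction that gains a small factor each time the frequency is multiplied by a constant. There is room for about $\log(1/\kappa)$ steps, and the total gain is of the form $\exp(-c\log^2(1/\kappa))$. This beats a power of $\lambda$ only if $\kappa(\lambda)\le\exp(-C\sqrt{\log\lambda})$. Such decay holds in $H^s$ for $s>\frac12$. Membership in a critical Besov space gives only a power of $\log\lambda$, and only along a sequence of scales. We therefore need a gain of the form $\exp(-\kappa^{-c})$.

\subsection{Main result}
\begin{theorem}\label{thm:main}
There is an absolute constant $q_0\in(0,1]$ such that the following holds for $0<q\le q_0$.
\begin{enumerate}
\item[(i)] For every $u_0\in\dot B^{1/2}_{2,q}(\R^3)$, the solution of \eqref{eq:NLS} is global and belongs to $C(\R;\dot B^{1/2}_{2,q})$. On compact time intervals it depends continuously on $u_0$ in this space.
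\item[(ii)] If $u_0\in B^{1/2}_{2,q}=\dot B^{1/2}_{2,q}\cap L^2$, then $u\in L^5(\R\times\R^3)\cap L^\infty(\R;B^{1/2}_{2,q})$, and there are $u_\pm\in B^{1/2}_{2,q}$ with
\[
 \lim_{t\to\pm\infty}\|u(t)-e^{\ii t\Delta}u_\pm\|_{B^{1/2}_{2,q}}=0 .
\]
\end{enumerate}
\end{theorem}

For every $q>0$, the space $B^{1/2}_{2,q}$ strictly contains $\bigcup_{s>1/2}H^s$. Theorem~\ref{thm:main} is a consequence of a quantitative criterion, which tests the datum at a single scale.

\begin{theorem}\label{thm:criterion}
There are absolute constants $p\ge1$, $c>0$, and $\lambda_0$ with the following property. Let $u_0\in\dot H^{1/2}(\R^3)$, and suppose that for some $\lambda\ge\lambda_0$
\begin{equation}\label{eq:criterion}
 (1+\|u_0\|_{\dot H^{1/2}})\,\kappa(\lambda)\le c(\log\lambda)^{-p},
 \qquad
 \bigl\||\xi|^{1/2}\widehat{u_0}\bigr\|_{L^2(|\xi|\ge\lambda)}\le c .
\end{equation}
Then $u$ exists on $[-\lambda,\lambda]$ and $\|u\|_{L^5([-\lambda,\lambda]\times\R^3)}\le2\lambda^4$. If also $\|u_0\|_2\le\lambda$, then $u$ is global and $\|u\|_{L^5(\R\times\R^3)}\le2\lambda^4$.
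\end{theorem}

\begin{corollary}\label{cor:log}
If $M\ge1$ and $\|\log^{p+2}(2+|\nabla|)u_0\|_{H^{1/2}}\le M$, then $u$ is global, scatters in $H^{1/2}$, and satisfies $\|u\|_{L^5(\R\times\R^3)}\le e^{CM}$ with an absolute constant $C$.
\end{corollary}

Together with persistence of regularity (Lemma~\ref{lem:persist}), the corollary recovers \cite[Theorem~1.1]{SZ}, including its uniform bound on balls of $H^s$.

\begin{remark}
We do not prove the conjecture. By \eqref{eq:kappa}, every $u_0\in\dot H^{1/2}$ satisfies \eqref{eq:criterion} with exponent $\frac12$ along a sequence $\lambda\to\infty$. Theorem~\ref{thm:criterion} with $p=\frac12$ would thus give global existence in $\dot H^{1/2}$ and scattering in $H^{1/2}$. Our $p$ is large, and $q_0=1/p$ is correspondingly small. Scattering for data of infinite mass also remains open. What we show is that a datum in $\dot H^{1/2}$ whose solution blows up in finite time must satisfy $\kappa(\lambda)\gtrsim_{u_0}(\log\lambda)^{-p}$ for \emph{all} large $\lambda$.
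\end{remark}

\subsection{Proof strategy}
We rescale so that the low-frequency energy is about $\eps^2$, with $\eps=N^{-\Gamma}$, and cut the frequencies below $N$ into unit cubes. Powers of $N$ are then harmless in all nonlinear terms. Put $\tau_k=\exp(k^\alpha)$ for a small $\alpha>0$.

\noindent\textbf{1. Directional interaction.}
A fast wave crosses the slow part of the solution only once. To express this, we pair the mass of the wave with the energy of the low frequencies across a hyperplane, using densities smoothed by a band-limited kernel. This functional is due to Su and Zhao \cite{SZ}; for related identities see Planchon--Vega \cite{PV} and Ifrim--Tataru \cite{IT}. We need a version in which the two frequency ranges differ by a constant rather than by a large factor.

\noindent\textbf{2. Frequency induction in unit steps.}
We prove Strichartz bounds at frequency $k$ on intervals of length $\tau_k$. These are long-time Strichartz estimates in the sense of Dodson \cite{Dodson12,Dodson19}. Passing from $k-1$ to $k$ costs a constant. A jump of size $m$ in frequency requires a second factor at frequency about $m$, and the induction closes if that factor has amplitude $\tau_m^{-c}$ with $c$ much larger than $\alpha$.

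\noindent\textbf{3. Dispersion of the high frequencies.}
We prove this amplitude bound up to an error in $L^2_t$. The high-frequency part of $F(u)$ is bounded in $L^1_x$, so the distant past contributes little in $L^\infty_x$. By pigeonholing, we find times at which the recent past also contributes little. This splitting of the past goes back to \cite{Bourgain99,Tao04}. We then show that the slow part of the solution cannot refocus a dispersed wave. For this we propagate the vector field $x+2\ii t\nabla$ along the linearized flow, using Step~1 and a normal form in the sense of Shatah \cite{Shatah}.

\noindent\textbf{4. Energy closure.}
Steps 2 and 3 are run in one bootstrap. At $k\sim N$ they cover times $\exp(cN^\alpha)$, which exceeds any fixed power of $\lambda$ when $N$ is a suitable power of $\log\lambda$. As in the $I$-method, almost conservation of a truncated energy and the interaction Morawetz estimate finish the proof. A bootstrap built on the same kind of truncated energy appears in \cite{Wang}.

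\subsection{Organization}
Section~\ref{sec:prelim} states the a priori estimate and sets up the bootstrap. Sections~\ref{sec:flux}, \ref{sec:induction}, and~\ref{sec:dispersion} carry out Steps 1, 2, and 3. Section~\ref{sec:completion} closes the bootstrap and deduces the results above.

\subsection{Notation}
We use the unitary Fourier transform with phase $e^{-\ii x\cdot\xi}$ and write $\la f,h\ra=\int\bar fh$. The norm $\|f\|_r$ is spatial, and $L^aL^r$ means $L^a_tL^r_x$ over the time interval under discussion. A translation $f(\cdot+y)$ acts in space and is independent of time.

For $H\in2^\Z$, let $Q_H$ be the Littlewood--Paley projection with symbol $\phi(\xi/H)-\phi(2\xi/H)$, where $\phi$ is a smooth cutoff equal to one on $|\xi|\le1$ and supported in $|\xi|\le2$. Thus $\|f\|_{\dot B^s_{2,q}}$ is the $\ell^q$ norm of the sequence $H^s\|Q_Hf\|_2$.

Fix an even $\varphi\in C_c^\infty((-\frac34,\frac34))$ with $\varphi\ge0$ and $\sum_{j\in\Z}\varphi(\cdot-j)=1$. For $n\in\Z^3$, let $|n|=\max_j|n_j|$, and let $P_n$ have symbol $\prod_j\varphi(\xi_j-n_j)$. The symbol of $P_{\le L}=\sum_{|n|\le L}P_n$ equals one for $|\xi|_\infty\le L+\frac14$ and zero for $|\xi|_\infty\ge L+\frac34$.

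We write $A\lesssim B$ if $A\le CB$, and $A\lap B$ if $A\le CN^CB$, with $C$ absolute. In particular, $C$ does not depend on the parameters $\eta,\Gamma,N$ below.

\section{Preliminary estimates}\label{sec:prelim}
\subsection{Multipliers and standard estimates}
Let $\rho(x)=\la x\ra^{-10}$, so that $\rho*\rho\lesssim\rho$. We call a Fourier multiplier \emph{tame} if its kernel $\check m$ satisfies $\la x\ra(|\check m|+|\nabla\check m|)\lap\rho$. This holds if the symbol is supported in $|\xi|\lesssim N$ and its derivatives of order at most $11$ are $\lap1$. In particular,
\begin{equation}\label{eq:band}
 |f|+|\nabla f|\lap\rho*|f|\qquad\text{if $\widehat f$ is supported in $|\xi|\lesssim N$.}
\end{equation}

We use the dispersive estimate $\|e^{\ii t\Delta}f\|_\infty\lesssim|t|^{-3/2}\|f\|_1$ and the Strichartz estimates, including the endpoint \cite{KT}:
\[
 \|h\|_{L^\infty L^2}+\|h\|_{L^2L^6}\lesssim\|h(t_0)\|_2+\|\Sch h\|_{L^2L^{6/5}} .
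\]
Schwartz data give global solutions of \eqref{eq:NLS} that lie in $C^1(\R;H^m)$ for every $m$ and conserve mass \cite{Cazenave}. They satisfy the interaction Morawetz estimate \cite{CKSTT04}
\begin{equation}\label{eq:morawetz}
 \|u\|_{L^4(J\times\R^3)}^4\lesssim\|u_0\|_2^2\sup_{t\in J}\|u(t)\|_{\dot H^{1/2}}^2 .
\end{equation}

Set
\[
 \alpha=\frac1{1000},\qquad\beta=\frac1{180},\qquad\tau_k=\exp(k^\alpha),\qquad\tau_n=\tau_{|n|}\quad(n\in\Z^3).
\]
If $j\ge1$, $0\le m\le j$, and $k\le j+4m+50$, then concavity gives $k^\alpha\le j^\alpha+4\alpha m^\alpha+1$. Since $4\alpha\le\beta$, we obtain
\begin{equation}\label{eq:weight}
 \tau_k\lesssim\tau_j\,\tau_m^\beta .
\end{equation}

\subsection{The a priori estimate}
\begin{proposition}\label{prop:apriori}
There are absolute constants $\eta,\Gamma,N_0>0$ with the following property. Let $N\ge N_0$ be a power of two, $\eps=N^{-\Gamma}$, and $\Lambda=\exp(N^{\alpha/2})$. Let $u$ solve \eqref{eq:NLS} with a Schwartz datum such that
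\begin{equation}\label{eq:data}
 \|\min\{|\xi|,1\}\widehat{u_0}\|_2+\|P_0u_0\|_4^2\le\eps,
 \qquad
 \||\xi|^{1/2}\widehat{u_0}\|_{L^2(|\xi|\ge1)}\le\eta^2 .
\end{equation}
If $\min\{T,\|u_0\|_2\}\le\Lambda$, then $\|u\|_{L^5([0,T]\times\R^3)}\le\Lambda$.
\end{proposition}

We choose $\eta$ small first. We then take $\Gamma$ so large that each of the finitely many factors $CN^C$ below is at most $\eps^{-1/100}$, and finally take $N_0$ large. Write
\[
 U=P_{\le N}u,\qquad\us=u-U,\qquad U_n=P_nU,\qquad v=U_0=P_0u .
\]
The number of nonzero pieces $U_n$ is $\lap1$. For a time interval $I$, define
\begin{align*}
 \|h\|_{S(I)}&=\|h\|_{L^\infty L^2}+\|h\|_{L^2L^6}+\eps^{-1/4}\sup_y\|v(\cdot+y)h\|_{L^2_{t,x}},\\
 \|G\|_{S^*(I)}&=\sup\bigl\{\|Gh\|_{L^1_{t,x}}:\|h\|_{S(I)}\le1\bigr\}.
\end{align*}
Both norms are monotone in the absolute value and invariant under translations. Hence convolution with an integrable kernel is bounded on both. Also $\|G\|_{S^*}\le\|G\|_{L^2L^{6/5}}$. We measure the size of an interval and the excess amplitude of the solution by
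\[
 \nu(I)=\int_I\|U(t)\|_4^4\dd t,\qquad
 g(t)=\max_{n\ne0}\bigl(\|U_n(t)\|_\infty-\tau_n^{-3\beta}\bigr)_+ .
\]

Until the end of Section~\ref{sec:closure}, we work under the hypotheses of Proposition~\ref{prop:apriori}, on an interval $J=[0,T']\subset[0,T]$ on which
\begin{gather}
 \|\nabla U\|_{L^\infty L^2}+\|U\|_{L^\infty L^4}^2\le\eps^{9/10},\tag{B1}\label{B1}\\
 \|\us\|_{S(J)}\le\eps^{9/10},\qquad\|\us\|_{L^\infty\dot H^{1/2}}\le\eta,\tag{B2}\label{B2}\\
 \|g\|_{L^2(J)}\le\eps^{9/10}.\tag{B3}\label{B3}
\end{gather}
The left sides are continuous in $T'$, and by \eqref{eq:data} the inequalities are strict for small $T'$. We will improve each of them by a factor of two.

\subsection{Products and the remainder}
By \eqref{B1}, Bernstein's inequality, and Sobolev embedding,
\begin{equation}\label{eq:pieces}
 \|U_n\|_{L^\infty L^r}\lesssim\eps^{9/10}\qquad
 (n\ne0,\ 2\le r\le\infty;\ \text{ or }\ n=0,\ 6\le r\le\infty).
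\end{equation}
For $m\ne0$ we may place $U_m$ in $L^\infty L^3$, and for $m=0$ we use the definition of $S$. Thus, for every $m$,
\begin{equation}\label{eq:kato}
 \sup_y\|U_m(\cdot+y)h\|_{L^2_{t,x}}\lesssim\eps^{1/4}\|h\|_S,\qquad
 \|U_mf\|_{S^*}\lesssim\eps^{1/4}\|f\|_{L^2_{t,x}} .
\end{equation}
The amplitude bound improves the first inequality.

\begin{lemma}\label{lem:pair}
For every $m\in\Z^3$ and $I\subset J$,
\[
 \sup_y\|U_m(\cdot+y)h\|_{L^2_{t,x}(I)}
 \lesssim\eps^{1/4}\tau_m^{-\beta}\|h\|_{S(I)}+\|g\|_{L^2(I)}\|h\|_{L^\infty L^2}.
\]
\end{lemma}
\begin{proof}
For $m=0$ this is \eqref{eq:kato}. Let $m\ne0$. When $g(t)\le\tau_m^{-3\beta}$, we have $\|U_m\|_3\le\|U_m\|_2^{2/3}\|U_m\|_\infty^{1/3}\lesssim\eps^{3/5}\tau_m^{-\beta}$, and we place $h$ in $L^6$. At the other times $\|U_m\|_\infty\le2g(t)$, and we place $h$ in $L^2$.
\end{proof}

Put $\EE=F(u)-F(U)$, so that $\Sch U=P_{\le N}(F(U)+\EE)$. The function
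\[
 \gamma(t)=\|\us(t)\|_6+\eps^{-1/4}\|v(t)\us(t)\|_2
\]
satisfies $\|\gamma\|_{L^2(J)}\le\eps^{9/10}$ by \eqref{B2}.

\begin{lemma}\label{lem:remainder}
Let $A$ be tame, $I\subset J$, and $L\le N/10$. Then
\begin{gather}
 \|A\EE\|_{S^*(I)}\lap\eps^{1/2}\|\gamma\|_{L^2(I)},\qquad\|A\EE(t)\|_2\lap\eps^{9/10}\gamma(t),\label{eq:remA}\\
 \|P_{\le L}\EE(t)\|_2\lap\eps^{9/10}\Bigl(\gamma(t)+\sum_{|n|\ge N/3}\|U_n(t)\|_6\Bigr)^2,\label{eq:remB}\\
 \|F(u)-F(v)\|_{L^\infty L^1}\lesssim1.\label{eq:L1}
\end{gather}
\end{lemma}
\begin{proof}
We have $|\EE|\lesssim|\us||U|^2+|\us|^3$, with $\|\us U\|_2\lap\eps^{1/4}\gamma$ and
\[
 \||\us|^3\|_1\le\|\us\|_6\|\us\|_3\|\us\|_2\lesssim\eps^{9/10}\gamma .
\]
Since $A$ maps $L^1$ into $L^{6/5}\cap L^2$ with norm $\lap1$, the bounds \eqref{eq:remA} follow from \eqref{eq:pieces} and \eqref{eq:kato}.

For \eqref{eq:remB}, expand $\EE$ into monomials in $\us$ and the $U_n$. Each contains $\us$ or its conjugate. A monomial that survives $P_{\le L}$ has a second factor that is either $\us$ or some $U_n$ with $|n|\ge N/3$. Place these two factors in $L^6$. Place the third in $L^2$ if it is $\us$, and in $L^6$ otherwise. The product lies in $L^{6/5}$ or in $L^2$, and we conclude by Bernstein's inequality.

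Finally, $\|F(u)-F(v)\|_1\lesssim\|u-v\|_2\|v\|_4^2+\|u-v\|_3^3\lesssim1$.
\end{proof}

\section{Directional interaction estimate}\label{sec:flux}
\subsection{The low-frequency energy}
For an integer $1\le L\le N/10$, set
\[
 w=P_{\le L}u,\qquad R=P_{\le L}F(u)-F(w),\qquad e=|\nabla w|^2+\tfrac12|w|^4 .
\]
By \eqref{B1}, $\|e\|_{L^\infty L^1}\lap\eps^{9/5}$ and $\|w\|_{L^\infty_{t,x}}\le\frac14$. Since $\Sch w=F(w)+R$, a direct computation gives
\begin{equation}\label{eq:energyid}
 \partial_te=2\nabla\cdot\Ren(\bar w_t\nabla w)-2\Ren(\bar w_tR).
\end{equation}

\begin{definition}
An interval $I\subset J$ is \emph{$L$-admissible} if $\|R\|_{L^2_{t,x}(I)}\le\eps$ and
\begin{equation}\label{eq:admissible}
 \Bigl|\int_I\!\int\zeta\,\Ren(\bar w_tR)\dd x\dd t\Bigr|\le\eps^2\|\zeta\|_{L^\infty_{t,x}}
\end{equation}
for every bounded real function $\zeta(t,x)$ with spatial Fourier support in $|\xi|_\infty\le1$.
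\end{definition}

Subintervals of an $L$-admissible interval are $L$-admissible. For fixed $L$ and $I$, define the translation-invariant quantities
\[
 \|h\|_\MM^2=\sup_{r\ge1,\ y\in\R^3}\frac1r\int_I\iint_{|x-x'-y|\le r}e(t,x')|h(t,x)|^2\dd x\dd x'\dd t,
 \qquad
 \|h\|_Y=\|h\|_S+\eps^{-1/2}\|h\|_\MM .
\]
We call a function $h\in C^1(I;H^2)$ \emph{fast} if its Fourier support lies, for all $t$, in one fixed half-space $\{\pm\xi_j\ge L+4\}$.

\subsection{The half-space interaction}
\begin{lemma}\label{lem:flux}
Let $I$ be $L$-admissible, let $h$ be fast, and put $G=\Sch h$. Then
\[
 \|h\|_\MM^2\lap\eps^{9/5}\bigl(\|h\|_{L^\infty L^2}^2+\|hG\|_{L^1_{t,x}}\bigr).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: Smoothed densities.} By symmetry, take the half-space $\xi_1\ge L+4$. Choose an even Schwartz function $\vartheta$ on $\R$ with $\|\vartheta\|_2=1$ and $\widehat\vartheta\ge0$ supported in $[-\frac12,\frac12]$. Then $\theta=\vartheta^2$ has integral one and Fourier support in $[-1,1]$, and it is positive on $[-1,1]$. For a function $f$ on $\R^3$, put
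\[
 [f](x_1)=\int\theta(x_1-y_1)f(y)\dd y .
\]
If $a_1\le\xi_1\le a_2$ on the Fourier support of $f$, then Plancherel's theorem applied to $y\mapsto\vartheta(x_1-y_1)f(y)$ gives the pointwise bounds
\begin{equation}\label{eq:current}
 (a_1-\tfrac12)[|f|^2]\le[\Imn(\bar f\partial_1f)]\le(a_2+\tfrac12)[|f|^2].
\end{equation}

Let $\mathsf m=[|h|^2]$ and $\mathsf e=[e]$. Insert $w_t=\ii(\Delta w-F(w)-R)$ in the flux in \eqref{eq:energyid} and integrate by parts in $x_2,x_3$. Together with the mass identity for $h$, this gives
\[
 \partial_t\mathsf m+2\partial_1\mathsf j_h=2[\Imn(\bar hG)],\qquad
 \partial_t\mathsf e+2\partial_1\mathsf j_w=-2[\Ren(\bar w_tR)],
\]
where
\[
 \mathsf j_h=[\Imn(\bar h\partial_1h)],\qquad
 \mathsf j_w=\sum_{j=1}^3[\Imn(\partial_j\bar w\,\partial_1\partial_jw)]+\bigl[\Imn\bigl(\overline{(F(w)+R)}\,\partial_1w\bigr)\bigr].
\]
We have $|F(w)||\nabla w|\le\frac14e$ and $|R||\nabla w|\le\frac12e+\frac12|R|^2$. Hence \eqref{eq:current} yields
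\begin{equation}\label{eq:speeds}
 \mathsf j_h\ge(L+3)\mathsf m,\qquad\mathsf j_w\le(L+2)\mathsf e+\tfrac12[|R|^2].
\end{equation}

\emph{Step 2: Monotonicity.} For fixed $a\in\R$, let
\[
 \mathcal Q(t)=\iint_{x_1-y_1>a}\mathsf m(t,x_1)\mathsf e(t,y_1)\dd x_1\dd y_1,
 \qquad0\le\mathcal Q\le\|h\|_2^2\|e\|_1 .
\]
Differentiating and using \eqref{eq:speeds}, we find
\[
 \mathcal Q'\ge2\int\mathsf m(y_1+a)\mathsf e(y_1)\dd y_1
 -\|\mathsf m\|_\infty\|R\|_2^2-2\|e\|_1\|hG\|_1-2\int\zeta\Ren(\bar w_tR)\dd x .
\]
Here $\zeta(t,x)$ is the convolution of $\theta$ with $y_1\mapsto\int_{y_1+a}^\infty\mathsf m(t)$, evaluated at $x_1$. It satisfies $0\le\zeta\le\|h\|_2^2$ and has Fourier support in $|\xi|_\infty\le1$. Also $\|\mathsf m\|_\infty\lesssim\|h\|_2^2$. Integrate over $I$, and use admissibility and $\theta*\theta\gtrsim\mathbf 1_{[-1,1]}$. This gives
\[
 \sup_a\int_I\iint_{|x_1-x_1'-a|\le1}e(t,x')|h(t,x)|^2\lap\eps^{9/5}\bigl(\|h\|_{L^\infty L^2}^2+\|hG\|_{L^1_{t,x}}\bigr).
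\]
A ball of radius $r\ge1$ is covered by $O(r)$ slabs of width two, and the lemma follows.
\end{proof}

\subsection{The linear estimate}
\begin{proposition}\label{prop:linear}
Let $I$ be $L$-admissible, and let $t_0$ be an endpoint of $I$. If $h$ is fast, then
\begin{equation}\label{eq:linear}
 \|h\|_Y\lesssim\|h(t_0)\|_2+\|\Sch h\|_{S^*}.
\end{equation}
If instead $h\in C^1(I;H^2)$ has Fourier support in $L+6\le|\xi|_\infty\lesssim N$, the same bound holds with $\lap$.
\end{proposition}
\begin{proof}
\emph{Step 1: The product with $v$.} Split $v=v'+\sum_{\Lambda^{-4}<H\le2}Q_Hv$, where $v'$ has frequency $\lesssim\Lambda^{-4}$. The sum has at most $N$ terms. Since $v=P_0w$, each $Q_Hv$ is the convolution of $\nabla w$ with a kernel bounded by $CH^2\rho(Hx)$. By Cauchy--Schwarz,
\[
 |Q_Hv(x)|^2\lesssim H\int\rho(H(x-x'))e(x')\dd x' .
\]
Decomposing $\rho$ dyadically gives $\|Q_Hv(\cdot+y)h\|_{L^2_{t,x}}\lesssim\|h\|_\MM$.

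If $\|u_0\|_2\le\Lambda$, Bernstein's inequality and mass conservation give $\|v'\|_{L^\infty L^3}\lesssim\Lambda^{-1}$. If $T\le\Lambda$, then $\|v'\|_{L^2L^\infty}\lesssim\Lambda^{1/2}\Lambda^{-2}\|\nabla v\|_{L^\infty L^2}\lesssim\Lambda^{-1}$. As $\Lambda^{-1}\le\eps$, in both cases
\[
 \sup_y\|v(\cdot+y)h\|_{L^2_{t,x}}\lesssim N\|h\|_\MM+\eps\bigl(\|h\|_{L^\infty L^2}+\|h\|_{L^2L^6}\bigr).
\]
Let $G=\Sch h$. We have $\|h\|_{L^\infty L^2}^2\le\|h(t_0)\|_2^2+2\|hG\|_{L^1_{t,x}}$ and $\|hG\|_{L^1_{t,x}}\le\|h\|_S\|G\|_{S^*}$. Lemma~\ref{lem:flux} and Young's inequality now give
\begin{equation}\label{eq:prelinear}
 \|h\|_Y\lesssim\|h(t_0)\|_2+\|G\|_{S^*}+\|h\|_{L^2L^6}.
\end{equation}

\emph{Step 2: Duality.} Let $f$ be a spacetime test function, and let $f^+$ be its sharp Fourier projection to the half-space of $h$. This projection is bounded on $L^{6/5}$. Solve $\Sch\psi=f^+$ with $\psi=0$ at the other endpoint of $I$. Then $\psi$ is fast, so \eqref{eq:prelinear} and the endpoint Strichartz estimate give $\|\psi\|_S\lesssim\|f\|_{L^2L^{6/5}}$. Integration by parts yields
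\[
 \Bigl|\int_I\la f,h\ra\dd t\Bigr|\le\|\psi(t_0)\|_2\|h(t_0)\|_2+\|\psi\|_S\|G\|_{S^*}.
\]
This bounds the last term of \eqref{eq:prelinear} and proves \eqref{eq:linear}. For the final assertion, apply \eqref{eq:linear} to each $P_nh$ and sum.
\end{proof}

\section{Nonlinear estimates and frequency induction}\label{sec:induction}
Admissibility at one level gives Strichartz bounds just above it, and these give admissibility at the next level on a longer interval.

\begin{proposition}\label{prop:induction}
Let $1\le k\le N/10$ be an integer, and let $I\subset J$ satisfy $\nu(I)\le\tau_k$. Then
\begin{equation}\label{eq:longtime}
 \|U_n\|_{S(I)}\le\eps^{4/5}\qquad(|n|\ge k).
\end{equation}
If $k>100$, then $I$ is $(k-5)$-admissible, and
\begin{equation}\label{eq:source}
 \|P_nF(U)\|_{S^*(I)}\lap\eps^{13/10}\qquad(|n|\ge k).
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: The range $k\le100$.} Here $\nu(I)\le3$. For $n\ne0$, Bernstein's and H\"older's inequalities give
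\begin{align*}
 \|P_nF(U)\|_{L^2L^{6/5}}&\lesssim\|\nabla F(U)\|_{L^2L^1}\lesssim\|\nabla U\|_{L^\infty L^2}\,\nu(I)^{1/2}\lesssim\eps^{9/10},\\
 \|P_n\EE\|_{L^2L^{6/5}}&\lesssim\|\us\|_{L^\infty L^2}\bigl(\nu(I)^{1/2}+\|\us\|_{L^\infty L^3}\|\us\|_{L^2L^6}\bigr)\lesssim\eps^{9/10}.
\end{align*}
By Strichartz, $U_n$ has norm $\lap\eps^{9/10}$ in $L^\infty L^2\cap L^2L^6$, hence in $L^3L^{18/5}$. Moreover,
\[
 \|v\|_{L^6L^{9/2}}\le\|v\|_{L^4_{t,x}}^{2/3}\|v\|_{L^\infty L^6}^{1/3}\lesssim\eps^{3/10}.
\]
H\"older's inequality gives $\|U_n\|_{S(I)}\lap\eps^{9/10}$, which implies \eqref{eq:longtime}.

\emph{Step 2: Good pairs.} Let $k>100$, and assume \eqref{eq:longtime} at all lower levels. Given $n\ne0$, put $k'=\min\{|n|,k-1\}$ and divide $I$ into at most $2\tau_k/\tau_{k'}$ intervals with $\nu\le\tau_{k'}$. Since $\tau_k\lesssim\tau_{k-1}$, we obtain
\begin{equation}\label{eq:subdivide}
 \|U_n\|_{S(I)}\lesssim\eps^{4/5}(1+\tau_k/\tau_n).
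\end{equation}
Call $(n,m)$ a \emph{good pair} if $|n|\ge|m|$ and $|n|+4|m|\ge k-50$. This forces $n\ne0$. For a good pair, Lemma~\ref{lem:pair}, \eqref{eq:subdivide}, \eqref{eq:weight}, and \eqref{B3} give
\begin{equation}\label{eq:goodpair}
 \sup_y\|U_m(\cdot+y)U_n\|_{L^2_{t,x}(I)}\lesssim\eps^{21/20}.
\end{equation}
All constants here and below are independent of $k$.

Expand $F(U)=\sum U_{n_1}\overline{U_{n_2}}U_{n_3}$. If a monomial survives $P_n$ with $|n|\ge k$, then $|n_1-n_2+n_3|\ge k-3$, so its two largest indices form a good pair. Thus \eqref{eq:goodpair} and \eqref{eq:kato} prove \eqref{eq:source}.

\emph{Step 3: Admissibility.} Let $L=k-5$ and $w_n=P_{\le L}U_n$. Then
\[
 R=P_{\le L}\EE+\sum_{\vec n}R_{\vec n},\qquad
 R_{\vec n}=P_{\le L}(U_{n_1}\overline{U_{n_2}}U_{n_3})-w_{n_1}\overline{w_{n_2}}w_{n_3}.
\]
The two terms of $R_{\vec n}$ cancel unless
\begin{equation}\label{eq:nocancel}
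 \max\{|n_1|,|n_2|,|n_3|,|n_1-n_2+n_3|\}\ge L-2 .
\end{equation}
In that case the two largest indices form a good pair. We place the third factor in $L^\infty_{t,x}$ and use \eqref{eq:remA} for $P_{\le L}\EE$. This gives $\|R\|_{L^2_{t,x}}\lap\eps^{9/5}$, so $\|R\|_{L^2_{t,x}}\le\eps$.

To prove \eqref{eq:admissible}, normalize $\|\zeta\|_{L^\infty_{t,x}}=1$ and write
\[
 \Ren(\bar w_tR)=\Imn\bigl((\Delta\bar w-\overline{F(w)})R\bigr).
\]
By \eqref{eq:remB} and \eqref{eq:subdivide}, $\|P_{\le L}\EE\|_{L^1L^2}\lap\eps^{5/2}$. Since $\|\Delta w-F(w)\|_{L^\infty L^2}\lesssim1$, this part of $R$ contributes $\lap\eps^{5/2}$.

For the other part, expand $\Delta w$ and $F(w)$ into cubes as well. Each resulting term has four or six factors, with indices ordered as $|m_1|\ge|m_2|\ge\cdots$. By the Fourier support of $\zeta$, the term vanishes unless the signed sum of all its indices has norm at most $6$. We claim that the indices of a nonzero term contain two disjoint good pairs.

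If $|m_1|\ge L-8$, then $(m_1,m_4)$ is good. So is $(m_2,m_3)$, because $|m_2|+4|m_3|\ge|m_1|-6$. If $|m_1|<L-8$, then \eqref{eq:nocancel} gives $|n_1-n_2+n_3|\ge L-2$. The indices that do not come from $R_{\vec n}$ then have a signed sum of norm at least $L-8$. Hence there are three of them, and each of the two triples contains a good pair. This proves the claim.

Now write the tame multipliers in such a term as convolutions. For fixed translations, apply \eqref{eq:goodpair} to both pairs and \eqref{eq:pieces} to any remaining factors. The sum of all terms is $\lap\eps^{21/10}$. Thus $I$ is $L$-admissible.

\emph{Step 4: The Strichartz bound.} For $|n|\ge k$, the function $U_n$ is fast at level $L$. Proposition~\ref{prop:linear}, \eqref{eq:source}, and \eqref{eq:remA} give
\begin{equation}\label{eq:refined}
 \|U_n\|_{S(I)}\lap\|U_n(\inf I)\|_2+\eps^{13/10}.
\end{equation}
By \eqref{eq:pieces}, this implies \eqref{eq:longtime} and closes the induction.
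\end{proof}

\section{Dispersion of the high frequencies}\label{sec:dispersion}
In this section we improve \eqref{B3}. For an integer $100<k\le N/10-5$, set
\begin{gather*}
 \ell=\tau_k,\qquad w=P_{\le k}u,\qquad\LL z=2|w|^2z+w^2\bar z,\\
 \Pi=P_{\le N}-P_{\le10k},\qquad\widetilde\Pi=P_{\le N+1}-P_{\le10k-1}.
\end{gather*}
Then $\widetilde\Pi\Pi=\Pi$ and $\log\ell\le N$. If $I\subset J$ and $|I|\le2\ell$, then $\nu(I)\le\tau_k$ by \eqref{B1}. Proposition~\ref{prop:induction} at the levels $k$ and $k+5$ shows that \eqref{eq:longtime} holds on $I$ and that $I$ is $k$-admissible. The quantities $e$, $\MM$, and $Y$ will refer to $L=k$.

\subsection{The linearized flow does not refocus}
\begin{lemma}\label{lem:focus}
Let $I\subset J$ have left endpoint $t_0$ and length at most $2\ell$. Let $z$ solve
\[
 \Sch z=\Pi\LL z,\qquad z(t_0)=\Pi u(t_0).
\]
Then $\|z\|_{S(I)}\lap\eps^{9/10}$, and for $t\in I$,
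\begin{equation}\label{eq:focus}
 \|z(t)\|_\infty\lap\|e^{\ii(t-t_0)\Delta}\widetilde\Pi u(t_0)\|_6+\ell^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
Proposition~\ref{prop:linear} and \eqref{eq:kato} give $\|z\|_S\lap\eps^{9/10}+\eps^{1/2}\|z\|_S$, which proves the first bound. For the second, translate in space and time so that we are estimating $z(0,0)$, with $t_0\le0$. We work on $[t_0,0]$.

\emph{Step 1: Duality.} Let $\psi$ solve the adjoint equation
\[
 \Sch\psi=2|w|^2\chi-w^2\bar\chi,\qquad\chi=\Pi\psi,
\]
where $\psi(0)$ is the kernel of $P_{\le N+1}$ times a unimodular constant. Differentiation shows that $\Ren\la\psi,z\ra$ is constant in time. With a suitable choice of the constant,
\[
 |z(0,0)|=\Ren\la\chi(t_0),\widetilde\Pi u(t_0)\ra .
\]
We use the vector field
\[
 X=x+2\ii t\nabla=e^{\ii t\Delta}xe^{-\ii t\Delta}=e^{\ii|x|^2/4t}(2\ii t\nabla)e^{-\ii|x|^2/4t},
\]
which commutes with $\ii\partial_t+\Delta$. Put $\YY=\|\chi\|_Y+\|X\chi\|_Y$. This is finite, since on functions with a fixed compact Fourier support the equation for $\chi$ is a linear ordinary differential equation in $\la x\ra^{-1}L^2$. With $f_0=e^{-\ii t_0\Delta}\widetilde\Pi u(t_0)$, Cauchy--Schwarz and H\"older give
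\[
 |z(0,0)|\lesssim\YY\,\|\la x\ra^{-1}f_0\|_2
 \lesssim\YY\bigl((\log\ell)^{1/3}\|f_0\|_6+\ell^{-1}\|f_0\|_2\bigr).
\]
It therefore suffices to prove $\YY\lap1$.

\emph{Step 2: A Hardy-type estimate.} Consider the coefficients
\[
 \mathcal A=\{\nabla w,\ w^2,\ w-v,\ v^2,\ \nabla v,\ \Delta v,\ \partial_tv\}.
\]
By \eqref{B1} and \eqref{eq:L1}, each has norm $\lap1$ in $L^\infty L^3$. We claim that
\begin{equation}\label{eq:hardy}
 \sup_y\|t\,a(\cdot+y)\chi\|_{L^2_{t,x}}\lap\eps^{1/2}\YY\qquad(a\in\mathcal A).
\end{equation}

We first check that every $a\in\mathcal A$ satisfies
\begin{equation}\label{eq:coeff}
 |a|\lap(\rho*e)^{1/2}+\tilde a,\qquad\|\tilde a\|_{L^2L^3}\le\eps .
\end{equation}
For $\nabla w$, $w^2$, and $v^2$, this holds with $\tilde a=0$ by \eqref{eq:band} and $v=P_0w$. It also holds for $w-v$, $\nabla v$, $\Delta v$, and $U_m$ with $0<|m|<k$, which are tame multipliers applied to $\nabla w$. It remains to treat
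\[
 \partial_tv=\ii\Delta v-\ii P_0F(U)-\ii P_0\EE .
\]
A monomial of $F(U)$ that equals $F(v)$, or that contains some $U_m$ with $0<|m|<k$, is $\lap(\rho*e)^{1/2}$. Any other monomial that survives $P_0$ has two indices of norm at least $k$. By \eqref{eq:longtime} and \eqref{eq:pieces}, its norm in $L^2L^3$ is $\lesssim\eps^{17/10}$. Finally, $\|P_0\EE\|_{L^2L^3}\lap\eps^{9/5}$ by \eqref{eq:remA}. This proves \eqref{eq:coeff}.

The last formula for $X$ gives
\[
 \|t\chi\|_6\lesssim\|X\chi\|_2,\qquad|t\chi|\lesssim|x|^{-2}*|X\chi| .
\]
The first inequality handles $\tilde a$. From the second, Cauchy--Schwarz on $|x|\le\ell$ and on its complement gives
\[
 |t\chi|^2\lesssim(\log\ell)\,W*|X\chi|^2+\ell^{-1}\|X\chi\|_2^2,
 \qquad W=|x|^{-2}\la x\ra\mathbf 1_{|x|\le\ell}.
\]
We have $\rho*W\lesssim\sum_r\rho*(r^{-1}\mathbf 1_{|x|\le r})$, summed over dyadic $1\le r\le2\ell$. Since the time interval has length at most $2\ell$, we conclude that
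\[
 \iint(\rho*e)(t,x+y)|t\chi|^2\dd x\dd t
 \lesssim(\log\ell)^2\|X\chi\|_\MM^2+\|e\|_{L^\infty L^1}\|X\chi\|_{L^\infty L^2}^2\lap\eps\YY^2 .
\]
This proves \eqref{eq:hardy}.

Set $\chi^\star=\rho*(|\chi|+|X\chi|+|t\chi|)$. From \eqref{eq:hardy}, the $L^\infty L^3$ bounds on $\mathcal A$, and $\|v^2\|_{L^\infty L^3}\lesssim\eps^{9/5}$, we get
\begin{equation}\label{eq:star}
 \|a\chi^\star\|_{L^2_{t,x}}\lap\YY\quad(a\in\mathcal A),\qquad
 \|v^2\chi^\star\|_{L^2_{t,x}}+\|v^2\chi^\star\|_{L^\infty L^2}\lap\eps^{1/2}\YY .
\end{equation}
Let $\omega=\la x\ra+|t|$. The identity $x\chi=X\chi-2\ii t\nabla\chi$, \eqref{eq:band}, and the definition of tameness give
\begin{equation}\label{eq:omega}
 \omega(|\chi|+|\nabla\chi|)\lap\chi^\star,\qquad
 |Af|+|XAf|\lap\rho*(\omega|f|)\quad\text{for tame }A .
\end{equation}

\emph{Step 3: Normal form.} Put $G=\Sch\chi=\Pi(2|w|^2\chi-w^2\bar\chi)$. When $X$ is applied to $v^2\bar\chi$, it produces the term $t\,v^2\nabla\bar\chi$, which \eqref{eq:hardy} does not control in $S^*$. We remove $v^2\bar\chi$ from the equation by means of the identity
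\[
 \Sch(v^2\bar\chi)=2\Delta(v^2\bar\chi)+G_1,\qquad
 G_1=\bar\chi\,(\ii\partial_t-\Delta)v^2-2\nabla v^2\cdot\nabla\bar\chi-v^2\bar G .
\]
The multiplier $B=\frac12\Delta^{-1}\Pi$ is tame, and $\widetilde\chi=\chi+B(v^2\bar\chi)$ satisfies
\[
 \Sch\widetilde\chi=2\Pi(|w|^2\chi)+G_2,\qquad G_2=-\Pi\bigl((w+v)(w-v)\bar\chi\bigr)+BG_1 .
\]

Apart from $v^2\bar G$, each term in $G_2$ is a tame multiplier applied to $a'a\bar\chi$ or $a'a\nabla\bar\chi$, with $a\in\mathcal A$ and $a'\in\{v,w,\nabla v\}$. For these $a'$ we have $\|a'f\|_{S^*}\lap\eps^{1/4}\|f\|_{L^2_{t,x}}$, by \eqref{eq:kato} and $\|\nabla v\|_{L^\infty L^3}\lesssim\eps^{9/10}$. For the term $v^2\bar G$, we use $\omega|G|\lap\rho*(|w|^2\chi^\star)$. Hence \eqref{eq:star} and \eqref{eq:omega} give
\[
 \|G_2\|_{S^*}+\|XG_2\|_{S^*}\lap\eps^{1/4}\YY .
\]
For the potential term, write
\[
 X\Pi(|w|^2\chi)=\Pi\bigl(|w|^2X\chi+2\ii t\,\chi\nabla|w|^2\bigr)+[x,\Pi](|w|^2\chi).
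\]
By \eqref{eq:kato} and \eqref{eq:hardy}, this expression and $\Pi(|w|^2\chi)$ have $S^*$ norm $\lap\eps^{1/2}\YY$. The values of $\widetilde\chi$ and $X\widetilde\chi$ at $t=0$ have $L^2$ norm $\lap1$. Proposition~\ref{prop:linear} therefore gives
\[
 \|\widetilde\chi\|_Y+\|X\widetilde\chi\|_Y\lap1+\eps^{1/4}\YY .
\]

It remains to estimate the correction. If $h$ has frequency $\lesssim N$, then $\|h\|_Y\lap\|h\|_{L^\infty L^2}+\|h\|_{L^2_{t,x}}$, by Bernstein's inequality and $\|h\|_\MM^2\le\|e\|_{L^\infty L^1}\|h\|_{L^2_{t,x}}^2$. Thus \eqref{eq:star} and \eqref{eq:omega} give
\[
 \|B(v^2\bar\chi)\|_Y+\|XB(v^2\bar\chi)\|_Y\lap\eps^{1/2}\YY .
\]
Altogether $\YY\lap1+\eps^{1/4}\YY$, so $\YY\lap1$.
\end{proof}

\subsection{Choice of the starting time}
Let $J_j=[j\ell,(j+1)\ell]\cap J$ and $g_0(t)=\|e^{\ii t\Delta}\widetilde\Pi u_0\|_6$. The endpoint Strichartz estimate and \eqref{eq:data} give $\|g_0\|_{L^2(\R)}\lesssim\eps$.

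\begin{lemma}\label{lem:start}
For each nonempty $J_j$, there is $t_0\in J\cap[j\ell-\frac\ell2,j\ell]$ such that
\[
 \|e^{\ii(t-t_0)\Delta}\widetilde\Pi u(t_0)\|_6\lap g_0(t)+\ell^{-1/9}\qquad(t\ge t_0).
\]
\end{lemma}
\begin{proof}
For $j=0$, take $t_0=0$. Let $j\ge1$ and $\ell_0=\ell^{1/3}$. Every monomial of $F(U)$ that survives $\widetilde\Pi$ has an index of norm at least $k$. By \eqref{eq:longtime}, \eqref{eq:kato}, \eqref{eq:pieces}, and \eqref{eq:remA}, we have $\|\widetilde\Pi F(u)\|_{L^2_{t,x}(J_{j-1})}\lap1$. Its norm in $L^1(J_{j-1};L^2)$ is then $\lap\ell^{1/2}$. Averaging over $t_0\in[j\ell-\frac\ell2,j\ell]$, we find a time with
\[
 \int_{t_0-\ell_0}^{t_0}\|\widetilde\Pi F(u(s))\|_2\dd s\lap\ell_0\ell^{-1/2}=\ell^{-1/6}.
\]
Duhamel's formula gives
\[
 e^{\ii(t-t_0)\Delta}\widetilde\Pi u(t_0)=e^{\ii t\Delta}\widetilde\Pi u_0
 -\ii\Bigl(\int_0^{t_0-\ell_0}+\int_{t_0-\ell_0}^{t_0}\Bigr)e^{\ii(t-s)\Delta}\widetilde\Pi F(u(s))\dd s .
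\]
By Bernstein's inequality, the second integral has $L^6$ norm $\lap\ell^{-1/6}$. For the first, note that $\widetilde\Pi F(v)=0$. The dispersive estimate and \eqref{eq:L1} then bound its $L^\infty$ norm by $\lap\ell_0^{-1/2}$. Its $L^2$ norm is at most $\|\widetilde\Pi u_0\|_2+\|\widetilde\Pi u(t_0-\ell_0)\|_2\lesssim1$. By interpolation, its $L^6$ norm is $\lap\ell_0^{-1/3}=\ell^{-1/9}$.
\end{proof}

\subsection{The amplitude bound}
\begin{proposition}\label{prop:amplitude}
We have $\|g\|_{L^2(J)}\lap\eps$.
\end{proposition}
\begin{proof}
Fix $n_*$ with $1\le K:=|n_*|\le N+1$, and put $\delta=\tau_K^{-3\beta}=\tau_K^{-1/60}$. It suffices to bound $(\|U_{n_*}(t)\|_\infty-\delta)_+$ in $L^2(J)$. If $\tau_K\le\eps^{-1}$, this function vanishes by \eqref{eq:pieces}. Assume $\tau_K>\eps^{-1}$, and take $k=\lceil2^{-1/\alpha}K\rceil$. For large $N$, we have $100<k\le N/10-5$ and $20k\le K$. Since $40^\alpha\le\frac32$,
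\begin{equation}\label{eq:scales}
 \ell\ge\tau_K^{1/2},\qquad\tau_{20k}\le\tau_K^{3/4}.
\end{equation}
Fix $j$, take $t_0$ from Lemma~\ref{lem:start}, and let $I=[t_0,(j+1)\ell]\cap J$. The function $z$ of Lemma~\ref{lem:focus} satisfies
\begin{equation}\label{eq:zbound}
 \|z(t)\|_\infty\lap g_0(t)+\ell^{-1/9}\qquad(t\in I).
\end{equation}
Put $b=U-z$, $b_n=P_nb$, $z_n=P_nz$, and
\[
 \sigma_I=\|g_0+g+\gamma\|_{L^2(I)},\qquad
 \mu_n=\frac{\tau_{20k}}{\tau_n}+\ell^{-1/27}+\sigma_I,\qquad
 D=\max_{|n|\ge20k}\frac{\|b_n\|_{S(I)}}{\mu_n}.
\]
For $k<|n|<20k$, \eqref{eq:longtime} and Lemma~\ref{lem:focus} give $\|b_n\|_S\le1\le\mu_n$. Hence $\|b_n\|_S\le(1+D)\mu_n$ whenever $|n|>k$.

\emph{Step 1: The equation for $b$.} For $|n|\ge20k$, we have $b_n(t_0)=0$ and
\[
 \Sch b_n=P_nP_{\le N}\bigl(F(U)-\LL z+\EE\bigr).
\]
Consider a monomial of $F(U)$ that survives $P_n$, and order its indices as $|m_1|\ge|m_2|\ge|m_3|$. Then $|m_1|+2|m_2|\ge|n|-3$, so $|m_1|>k$. Substitute $U_{m_1}=b_{m_1}+z_{m_1}$. Since $w=\sum_{|m|\le k}U_m$, the terms with $z_{m_1}$ and $|m_2|\le k$ cancel the contribution of $\LL z$ exactly. Up to conjugations, two kinds of terms remain.

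The first kind is $b_{m_1}U_{m_2}U_{m_3}$. By \eqref{eq:kato}, Lemma~\ref{lem:pair}, and \eqref{eq:weight}, its $S^*$ norm is
\[
 \lesssim\eps^{1/4}\bigl(\tau_{m_2}^{-\beta}(1+D)\mu_{m_1}+\|g\|_{L^2(I)}\bigr)\lesssim\eps^{1/4}(1+D)\mu_n .
\]

The second kind is $z_{m_1}U_{m_2}U_{m_3}$ with $|m_2|>k$. When $g_0(t)\le\ell^{-1/9}$, interpolating \eqref{eq:zbound} with $L^2$ gives $\|z_{m_1}\|_3\lap\ell^{-1/27}$. At the other times $\|z_{m_1}\|_\infty\lap g_0(t)$. Applying \eqref{eq:longtime} to $U_{m_2}$, we get
\[
 \|z_{m_1}U_{m_2}\|_{L^2_{t,x}}\lap\ell^{-1/27}+\|g_0\|_{L^2(I)}\le\mu_n .
\]
By \eqref{eq:kato}, the $S^*$ norm of such a term is $\lap\eps^{1/4}\mu_n$.

The contribution of $\EE$ is $\lap\eps^{1/2}\mu_n$ by \eqref{eq:remA}. Proposition~\ref{prop:linear} now gives $D\lap\eps^{1/4}(1+D)$, so $D\lap\eps^{1/4}$.

\emph{Step 2: Summation over the windows.} By \eqref{eq:scales}, $\mu_{n_*}\lesssim\delta+\sigma_I$. Bernstein's inequality gives
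\[
 \|b_{n_*}\|_{L^\infty_{t,x}(I)}+\|b_{n_*}\|_{L^2L^\infty(I)}\lap\eps^{1/4}(\delta+\sigma_I).
\]
If $\sigma_I\le\delta$, then $|b_{n_*}|\le\delta/2$ on $I$. Otherwise $\|b_{n_*}\|_{L^2L^\infty}\lap\eps^{1/4}\sigma_I$. Moreover, $\ell^{-1/9}\le\tau_K^{-1/18}\le\eps^{1/30}\delta$, so \eqref{eq:zbound} gives $\|z_{n_*}(t)\|_\infty\le\delta/2+CN^Cg_0(t)$. In both cases,
\[
 \bigl\|(\|U_{n_*}\|_\infty-\delta)_+\bigr\|_{L^2(I)}\lap\|g_0\|_{L^2(I)}+\eps^{1/4}\|g+\gamma\|_{L^2(I)} .
\]
The intervals $I$ cover $J$ with bounded overlap. Squaring and summing in $j$, and using \eqref{B2} and \eqref{B3}, we obtain the bound $\lap\eps+\eps^{23/20}$.
\end{proof}

\section{Global existence and scattering}\label{sec:completion}
\subsection{Closing the bootstrap}\label{sec:closure}
\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Proposition~\ref{prop:amplitude} improves \eqref{B3}. We turn to \eqref{B1} and \eqref{B2}.

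\emph{Step 1: The truncated energy.} If $T\le\Lambda$, then $\nu(J)\le\Lambda$. Otherwise $\|u_0\|_2\le\Lambda$, and \eqref{B1}--\eqref{B2} give $\|u\|_{L^\infty\dot H^{1/2}}^2\lesssim\Lambda$. By \eqref{eq:morawetz}, in either case
\begin{equation}\label{eq:total}
 \nu(J)\lap\Lambda^3 .
\end{equation}
For large $N$, this implies $\nu(J)\le\tau_L$ with $L=\lfloor N/20\rfloor$. Thus Proposition~\ref{prop:induction} applies on all of $J$ at the levels $L$ and $L+5$.

The level $L+5$ shows that $J$ is $L$-admissible. Integrate \eqref{eq:energyid} and take $\zeta=\mathbf 1_{[0,t]}$ in \eqref{eq:admissible}. By \eqref{eq:data},
\[
 \|e(t)\|_1\le\|e(0)\|_1+2\eps^2\lap\eps^2 .
\]
At the level $L$, \eqref{eq:refined} and \eqref{eq:data} give $\|U_n\|_{S(J)}\lap\eps$ for $|n|\ge L$. Since $U=P_{\le L}u+\sum_{|n|>L}U_n$, the left side of \eqref{B1} is $\lap\eps$.

\emph{Step 2: Frequencies above $N$.} For dyadic $H\ge N$, put
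\[
 x_H=\|Q_H\us\|_{S(J)},\qquad d_H=\|Q_Hu_0\|_2 .
\]
Split $Q_H$ into six multipliers with uniformly integrable kernels, each supported in a half-space $\pm\xi_j\ge H/4$. Each piece of $Q_H\us$ is fast at level $L$, so \eqref{eq:linear} gives
\[
 x_H\lesssim d_H+\|Q_H(1-P_{\le N})F(u)\|_{S^*(J)}.
\]
For $H\le2^{10}N$, the estimates \eqref{eq:source} and \eqref{eq:remA} give $x_H\lap\eps$.

For $H>2^{10}N$, put $h=\sum_{H'\ge H/16}Q_{H'}\us$. Then $Q_HF(u-h)=0$, and
\[
 |F(u)-F(u-h)|\lesssim|h|\bigl(|v|^2+|u-v|^2+|h|^2\bigr).
\]
Both $u-v$ and $h$ have norm $\lesssim\eta$ in $L^\infty L^3$. By H\"older's inequality and \eqref{eq:kato},
\[
 x_H\lesssim d_H+\eta^2\sum_{H'\ge H/16}x_{H'}\qquad(H>2^{10}N).
\]
For $s\in\{\frac1{100},\frac12\}$, the sequence $H^sx_H$ belongs to $\ell^2$ because $u$ is smooth. If $\eta$ is small, Young's inequality for sequences and absorption give
\[
 \|H^sx_H\|_{\ell^2}\lesssim\|H^sd_H\|_{\ell^2}+N^C\eps .
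\]
With $s=\frac12$, we get $\|\us\|_{L^\infty\dot H^{1/2}}\lesssim\eta^2+N^C\eps$, which is at most $\eta/2$. With $s=\frac1{100}$, interpolating the two bounds in \eqref{eq:data} gives $\|H^sd_H\|_{\ell^2}\lesssim\eps^{49/50}$. Hence $\|\us\|_{S(J)}\le\sum_Hx_H\lap\eps^{49/50}$.

\emph{Step 3: Conclusion.} All bootstrap hypotheses have been improved by a factor of two, so they hold on $J=[0,T]$. By \eqref{eq:total}, $\|U\|_{L^5_{t,x}}^5\le\nu(J)\|U\|_{L^\infty_{t,x}}\lap\Lambda^3$. The Littlewood--Paley inequality and Bernstein's inequality from the admissible space $L^5L^{30/11}$ give $\|\us\|_{L^5_{t,x}}\lesssim\|H^{1/2}x_H\|_{\ell^2}\lesssim1$. Therefore $\|u\|_{L^5_{t,x}}\le\Lambda$ for large $N$.
\end{proof}

\subsection{Scaling and rough data}
We use the following standard local theory \cite{CW,KM,Cazenave}. Each $u_0\in\dot H^{1/2}$ has a unique maximal solution that is continuous in $\dot H^{1/2}$ and belongs to $L^5_{t,x}$ on compact time intervals. On such intervals it depends continuously on $u_0$ in both norms. The $L^5_{t,x}$ norm diverges at a finite endpoint of the lifespan. On any interval on which it is finite, $|\nabla|^{1/2}u\in L^\infty L^2\cap L^{10/3}_{t,x}$. If it is finite on $\R$, then $u$ scatters in $\dot H^{1/2}$, and also in $L^2$ when $u_0\in L^2$.

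\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $p=2\Gamma/\alpha$. Choose a power of two $N$ with
\[
 (3\log\lambda)^{2/\alpha}\le N<2(3\log\lambda)^{2/\alpha}.
\]
Then $\lambda^3\le\Lambda\le\lambda^4$, and $\eps$ is comparable to $(\log\lambda)^{-p}$, with constants depending only on $\Gamma$. The datum $u_0^\lambda$ of the rescaled solution \eqref{eq:scaling} satisfies
\[
 \|\min\{|\xi|,1\}\widehat{u_0^\lambda}\|_2=\kappa(\lambda),\qquad
 \|P_0u_0^\lambda\|_4^2\le\|P_0u_0^\lambda\|_3\|P_0u_0^\lambda\|_6\lesssim\|u_0\|_{\dot H^{1/2}}\,\kappa(\lambda).
\]
For small $c$, the hypothesis \eqref{eq:criterion} therefore gives \eqref{eq:data} with strict inequalities. The interval $[0,\lambda]$ becomes $[0,\lambda^3]$. If $\|u_0\|_2\le\lambda$, then $\|u_0^\lambda\|_2\le\lambda^{3/2}<\Lambda$.

Approximate $u_0^\lambda$ by Schwartz data in $\dot H^{1/2}$, and also in $L^2$ in the second case. Proposition~\ref{prop:apriori} and continuous dependence give $\|u^\lambda\|_{L^5([0,T]\times\R^3)}\le\lambda^4$ for every $T$ in the lifespan, subject to $T\le\lambda^3$ in the first case. The blowup criterion gives existence. Negative times follow by considering $\overline{u(-t)}$.
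\end{proof}

\subsection{Persistence of regularity and scattering}
\begin{lemma}\label{lem:persist}
Let $s>0$, $0<q<\infty$, and $u_0\in\dot H^{1/2}\cap\dot B^s_{2,q}$. Suppose that $\|u\|_{L^5(I\times\R^3)}\le Z$ on an interval $I\ni0$. Then $u\in C(I;\dot B^s_{2,q})$ and
\[
 \|u\|_{L^\infty(I;\dot B^s_{2,q})}\le C(s,q,Z)\|u_0\|_{\dot B^s_{2,q}} .
\]
If $I=\R$, then $u$ scatters in $\dot B^s_{2,q}$. On compact subintervals of $I$, the solution depends continuously on the datum in $\dot H^{1/2}\cap\dot B^s_{2,q}$.
\end{lemma}
\begin{proof}
Divide $I$ into finitely many intervals on which $\|u\|_{L^5_{t,x}}\le\sigma$, and work outward from $t=0$. On one such interval, with initial time $t_0$, let $x_H$ be the norm of $Q_Hu$ in $L^\infty L^2\cap L^{10/3}_{t,x}$, and let $d_H=\|Q_Hu(t_0)\|_2$. The operator $Q_H$ annihilates $F(\sum_{H'\le H/32}Q_{H'}u)$. The Strichartz estimate with forcing in $L^{10/7}_{t,x}$ therefore gives
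\[
 x\le Cd+C\sigma^2\mathcal Kx,\qquad(\mathcal Kx)_H=\sum_{H'\ge H/16}x_{H'} .
\]
The positive operator $\mathcal K$ is bounded for the norm $\sup_HH^{1/2}x_H$, which is finite by the local theory. It is also bounded for the quasi-norm $\|H^sx_H\|_{\ell^q}$. For small $\sigma=\sigma(s,q)$, iteration gives
\begin{equation}\label{eq:envelope}
 x\le C\sum_{j\ge0}(C\sigma^2\mathcal K)^jd,\qquad
 \|H^sx_H\|_{\ell^q}\lesssim_{s,q}\|H^sd_H\|_{\ell^q}.
\end{equation}
This proves the bound. Each function $e^{-\ii t\Delta}Q_Hu(t)$ is continuous in $L^2$ and, if $I=\R$, has limits as $t\to\pm\infty$. Continuity and scattering follow by dominated convergence in $H$. Along a convergent sequence of data, each dyadic piece of the solution converges by the $\dot H^{1/2}$ theory, and \eqref{eq:envelope} makes the tails uniformly small. This gives continuous dependence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
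Take $q_0=1/p$, and let $u_0\in\dot B^{1/2}_{2,q}\subset\dot H^{1/2}$ with $q\le q_0$. From \eqref{eq:kappa},
\[
 \kappa(2^j)\lesssim\sum_{i\in\Z}2^{-|i-j|/2}\,2^{i/2}\|Q_{2^i}u_0\|_2,
\]
so $\sum_j\kappa(2^j)^q<\infty$. Since the harmonic series diverges, $\liminf_{j\to\infty}j\,\kappa(2^j)^q=0$. As $p\le1/q$, it follows that
\[
 \liminf_{j\to\infty}j^p\kappa(2^j)=0 .
\]
The second condition in \eqref{eq:criterion} holds for all large $\lambda$. Hence Theorem~\ref{thm:criterion} applies with arbitrarily large $\lambda$, and $u$ is global. If $u_0\in L^2$, we may take $\lambda\ge\|u_0\|_2$, and then $u\in L^5(\R\times\R^3)$. Lemma~\ref{lem:persist} and the local theory give the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:log}]
Splitting at $|\xi|=\lambda^{1/2}$ shows that, for $\lambda\ge2$,
\[
 \kappa(\lambda)+\||\xi|^{1/2}\widehat{u_0}\|_{L^2(|\xi|\ge\lambda)}\le C_pM(\log\lambda)^{-p-2}.
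\]
Also $\|u_0\|_{H^{1/2}}\le C_pM$. Thus \eqref{eq:criterion} and $\|u_0\|_2\le\lambda$ hold for $\lambda=e^{C'M}$, with $C'$ a large absolute constant. Theorem~\ref{thm:criterion} gives the spacetime bound, and scattering follows.
\end{proof}

\end{document}
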